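\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bH}{\overline{H}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Unique Representing Measures in Stochastic Control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz solutions of the dynamic programming equation of a
strictly convex, periodic, stochastic control problem on $\R^n$ correspond
bijectively, up to additive constants, to the compactly supported probability
measures on $\R^n$. This is a Martin theorem, including uniqueness of the
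spectral measure, for an equation that is linear neither in the usual nor in
the max-plus sense. As an application, we classify all entire solutions of
$\Delta u+H(x,Du)=\lambda$. Above the critical value of $\lambda$, they are
parametrised by the probability measures on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a control system with infinite horizon is to find all
the solutions of its dynamic programming equation. There are two extreme cases
in which the answer is known. When there is noise but no control, the equation
is linear, and Martin's theory~\cite{martin,dynkin} represents each positive
solution by a unique measure on the minimal boundary. When there is control but
no noise, the equation is linear over the max-plus algebra, and Akian, Gaubert,
and Walsh~\cite{AGW} represent each solution by a max-plus measure on a similar
boundary; see also~\cite{ishii}. Uniqueness is then lost. Walsh~\cite{walsh}
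found a substitute for it: on a countable state space, one of the representing
measures is smaller than all the others.

We consider problems having both control and noise. The state moves in $\R^n$
according to $dX=\alpha\,dt+\sqrt2\,dW$, where $W$ is a Brownian motion, and
the drift $\alpha$ is chosen at a running cost $L(X,\alpha)$. Writing
$H(x,p):=\sup_\alpha(\alpha\cdot p-L(x,\alpha))$, the dynamic programming
equation is
\begin{equation}\label{eq:dp}
\partial_tv+\Delta v+H(x,Dv)=0\qquad\text{on $[0,\infty)\times\R^n$.}
\end{equation}
We assume throughout that $H$ is smooth and $\Z^n$-periodic in $x$, that
$D^2_pH$ is positive definite everywhere, and that, for some $q>1$ and $A>0$,
\begin{equation}\label{eq:growth}
H\ge \frac{|p|^q}{A}-A,\qquad |D_pH|\le A(1+|p|)^{q-1},\qquad
|D_xH|\le A(1+|p|)^q .
\end{equation}
By a \emph{solution} of~\eqref{eq:dp}, we mean a classical one with $Dv$
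bounded. Reversing time identifies these with the Lipschitz ancient solutions
of the viscous Hamilton--Jacobi equation.

The simplest solutions are the \emph{plane waves}
\[
\ell_p(t,x):=p\cdot x+\varphi_p(x)-\bH(p)t,\qquad p\in\R^n,
\]
where $\varphi_p$ is periodic and $\bH$ is the effective Hamiltonian.
(These are recalled in the next section.) One expects the plane waves to form
the minimal boundary. The difficulty is that, in general, neither the sum nor
the maximum of two solutions is a solution, and so there is no operation with
which to combine them.

Our starting point is that Martin's spectral measure can be described without
any such operation: it is the exit law of the conditioned process. The
counterpart of this process for a solution $v$ is its \emph{optimal process}
\begin{equation}\label{eq:sde}
dX_t=D_pH\big(X_t,Dv(t,X_t)\big)\,dt+\sqrt2\,dW_t .
\end{equation}
We prove the following.

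\begin{theorem}\label{thm:main}
Let $v$ be a solution of~\eqref{eq:dp}, and start its optimal process at
$X_0=0$. Then $X_t/t$ converges almost surely to $D\bH(\Pi)$, where $\Pi$ is a
bounded random vector that generates the tail $\sigma$-field of $X$ up to null
sets. Let $\nu_v$ be the law of $\Pi$.

The map $v\mapsto\nu_v$ is a bijection from the solutions with $v(0,0)=0$ onto
the compactly supported probability measures on $\R^n$. Over the measures
supported in any fixed compact set, it is a homeomorphism for locally uniform
convergence of solutions and weak convergence of measures.
\end{theorem}

We call $\nu_v$ the \emph{representing measure} of $v$. That of $\ell_p$ is the
Dirac mass at~$p$.

The equation that corresponds most directly to those
of~\cite{martin,AGW,walsh} is the stationary one,
\begin{equation}\label{eq:stat}
\Delta u+H(x,Du)=\lambda\qquad\text{on $\R^n$.}
\end{equation}
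Here no condition at infinity is needed. We attach to $u$ the optimal process
and the representing measure $\nu_u$ of $u(x)-\lambda t$.

\begin{theorem}\label{thm:stat}
Let $\lambda_0:=\min\bH$. Equation~\eqref{eq:stat} has no $C^2$ solution if
$\lambda<\lambda_0$, and exactly one up to an additive constant if
$\lambda=\lambda_0$. If $\lambda>\lambda_0$, then, for every $C^2$ solution
$u$, the direction $X_t/|X_t|$ converges almost surely. The map sending $u$ to
the law of this limit is a homeomorphism from the solutions with $u(0)=0$ onto
the probability measures on $S^{n-1}$. Moreover, $\nu_u$ is carried by
$\{\bH=\lambda\}$, and
\begin{equation}\label{eq:maxplus}
\lim_{\epsilon\downarrow0}\epsilon\,u(x/\epsilon)=\max_{p\in\supp\nu_u}p\cdot x
\qquad\text{for all $x\in\R^n$.}
\end{equation}
\end{theorem}

The right-hand side of~\eqref{eq:maxplus} is a max-plus combination of linear
functions. So a max-plus representation reappears at large scales, but it
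retains only the support of the measure.

The closest earlier results concern Hamiltonians of the form
$|p|^2+a(x)\cdot p+V(x)$, for which the Cole--Hopf substitution $h=e^v$ makes
the equation linear. For these, Theorem~\ref{thm:stat} reduces to the
description of the positive solutions of a periodic elliptic equation due to
Agmon~\cite{agmon}; see also Pinsky~\cite{pinsky}. For $H=|p|^2$,
Theorem~\ref{thm:main} reduces to Widder's description of the positive ancient
solutions of the heat equation~\cite{widder}. Gallay and Scheel~\cite{GS} use
the latter to parametrise the entire solutions of Burgers' equation.

For nonlinear problems, Akian and Gaubert~\cite{AG} describe the solutions when
the state space is finite. On $\R^n$, Kaise and Sheu~\cite{KS} and
Ichihara~\cite{ichihara} study which $\lambda$ admit solutions, uniqueness at
the critical value, and transience of the optimal process at the other values.
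Large families of solutions have been constructed from measures by Hamel and
Nadirashvili~\cite{HN} for the Fisher--KPP equation, and by Monneau,
Roquejoffre, and Roussier-Michon~\cite{MRR} for forced mean curvature motion.
We know of no previous classification of all the solutions of~\eqref{eq:dp},
or of~\eqref{eq:stat} with $n\ge2$ and $\lambda>\lambda_0$, when the equation
cannot be linearised, even for $H$ independent of $x$. Our hypotheses do leave
out the pure powers $|p|^q$ with $q\neq2$, whose Hessians are degenerate or
singular at the origin.

The proof of uniqueness rests on a balance between two estimates. At time $t$,
the slope of $v$ along the optimal process is within about $t^{-1/2}$ of $\Pi$,
and the position is within about $t^{1/2}$ of $tD\bH(\Pi)$. The product of
these errors is bounded. It follows that two solutions with the same measure
have optimal processes at finite relative entropy. Identifying the tail
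$\sigma$-field then shows that this entropy vanishes.

Several ingredients are borrowed. Testing the difference of two solutions
against both optimal processes is the monotonicity argument of Lasry and
Lions~\cite{LL}. The differential inequality of Lemma~\ref{lem:decay} is of the
kind that governs the covariance in Eldan's stochastic
localisation~\cite{eldan}. The treatment of the tail follows the zero--two laws
of Derriennic~\cite{derriennic} and uses a coupling of Mineka's
type~\cite{lindvall}. The existence proof uses a finite-dimensional form of the
duality for stochastic optimal transport~\cite{MT}.

The standard facts we need are collected in Section~\ref{sec:prelim}. The
theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples}
is devoted to examples.

\section{Preliminaries}\label{sec:prelim}

In each statement, $R$ denotes a bound on the gradients of the solutions
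involved. The letters $c$ and $C$ denote positive constants that depend only on
$n$, $H$, and $R$, unless we indicate otherwise. The standard basis of $\R^n$
is $e_1,\dots,e_n$.

We use two facts from parabolic theory~\cite{LSU}. Firstly, a solution on
$[s,T]\times\R^n$ with $|Dv|\le R$ is smooth, and each of its derivatives of
positive order is bounded on $[s,T-1]\times\R^n$ in terms of $R$. So the
solutions on $[0,\infty)$ with $v(0,0)=0$ and $|Dv|\le R$ form a compact set,
on which locally uniform convergence implies that of the derivatives. Secondly,
suppose that all derivatives of positive order of a function $g$ are bounded.
Then there is a solution with the same property on some interval ending at $T$,
with $v(T,\cdot)=g$. It can be continued backwards as long as $Dv$ remains
bounded.

For each $p\in\R^n$, there is a unique number $\bH(p)$, and a unique smooth
periodic function $\varphi_p$ with $\varphi_p(0)=0$, such that
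\[
\Delta\varphi_p+H(x,p+D\varphi_p)=\bH(p).
\]
This is the viscous cell problem; see~\cite{BS,gomes}. Both $\varphi_p$ and
$\bH(p)$ are smooth in $p$, by the implicit function theorem and the Fredholm
alternative. Integrating over a period and using Jensen's inequality shows that
$\bH$ is superlinear.

Put $b_v:=D_pH(x,Dv)$. Differentiating in $p$, we see that
$\psi_p:=D_p\ell_p=x+D_p\varphi_p-tD\bH(p)$ satisfies
\begin{equation}\label{eq:corrector}
\partial_t\psi_p+\Delta\psi_p+b_{\ell_p}\cdot D\psi_p=0 .
\end{equation}
Differentiate once more, and integrate against the invariant density of
$\Delta+b_{\ell_p}\cdot D$ on the torus. This expresses $D^2\bH(p)(\xi,\xi)$ as
an average of $D_p^2H\big(D(\xi\cdot\psi_p),D(\xi\cdot\psi_p)\big)$, which is
positive for $\xi\ne0$. Hence $D\bH$ is a diffeomorphism of $\R^n$.

We write $\PP^v_{s,x}$ for the law of the process~\eqref{eq:sde} started from
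$x$ at time $s$, and $\E^v_{s,x}$ for the expectation, omitting indices that
are clear from the context. The filtration is $(\mathcal F_t)$. The drift is
bounded, and so the transition densities have Gaussian lower
bounds~\cite{aronson}. For a function $w$, we define the \emph{energy}
\[
\En^v_t(w):=\E^v_{s,x}\int_s^t|Dw(r,X_r)|^2\,dr .
\]
Lastly, the relative entropy of two probability measures satisfies
\begin{equation}\label{eq:entropy}
\gamma(E)\log\frac1{\mu(E)}\le\Ent(\gamma|\mu)+\log2
\qquad\text{for all measurable sets $E$.}
\end{equation}

\section{Proofs}\label{sec:proofs}

The first lemma is Bernstein's estimate, in the form used by
Lions~\cite{lions}.

\begin{lemma}\label{lem:bernstein}
Every $C^2$ solution of~\eqref{eq:stat} has bounded gradient. If all
derivatives of positive order of $g$ are bounded, then there is a solution on
$[0,T]$ with $v(T,\cdot)=g$, and its gradient is bounded in terms of
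$\sup(|Dg|+|D^2g|)$, independently of $T$.
\end{lemma}

\begin{proof}
In the first case, $u$ is smooth by elliptic regularity, and we put
$v:=u-\lambda t$. In the second, $\partial_tv$ is annihilated by
$\partial_t+\Delta+b_v\cdot D$, and so is bounded by
$\sup|\Delta g+H(x,Dg)|$. Let $z:=|Dv|^2$. Since
$n|D^2v|^2\ge(H+\partial_tv)^2$, we get from~\eqref{eq:growth} that
\[
\partial_tz+\Delta z+b_v\cdot Dz=2|D^2v|^2-2D_xH\cdot Dv\ge cz^q-C .
\]
Here the constants depend only on $n$, $H$, and the bound on $\partial_tv$.
The second statement follows from the maximum principle.

For the first, let $\eta$ be a cutoff function equal to one on a given unit
ball, and let $N\ge\max(2,2/(q-1))$. At a maximum point of $Z:=\eta^Nz$, the
inequality above and the bound $|b_v|\le C(1+z^{(q-1)/2})$ give
$cZ^q\le C(1+Z+Z^{(q+1)/2})$. So $Z$ is bounded, independently of the ball.
\end{proof}

\begin{lemma}\label{lem:ito}
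Let $v$ and $v'$ be solutions on $[s,T]$, and let $w:=v-v'$. Under
$\PP^v_{s,x}$,
\[
d\,w(t,X_t)=B\,dt+\sqrt2\,Dw\cdot dW_t,
\qquad\text{where}\quad c|Dw|^2\le B\le C|Dw|^2 .
\]
The entropy of $\PP^v_{s,x}$ relative to $\PP^{v'}_{s,x}$ on $\mathcal F_t$ is
at most $C\En^v_t(w)$.
\end{lemma}

\begin{proof}
By It\^o's formula, the drift is
\[
B=H(x,Dv')-H(x,Dv)-D_pH(x,Dv)\cdot(Dv'-Dv),
\]
and the bounds follow from those on $D_p^2H$ over $\{|p|\le R\}$. By Girsanov's
theorem, the entropy equals $\frac14\E^v\int_s^t|b_v-b_{v'}|^2dr$.
\end{proof}

In particular, $w(t,X_t)$ is a submartingale under $\PP^v$ and a
supermartingale under $\PP^{v'}$.

\begin{lemma}\label{lem:shift}
If $t\ge s+1$ and $F\ge0$ is a Borel function, then
\[
\E^v_{s,x}F(X_t+z)\le C\big(\E^v_{s,x}F(X_t)^2\big)^{1/2},
\]
where $C$ depends also on a bound for $|z|$.
\end{lemma}

\begin{proof}
The process $X_r+(r-t+1)_+z$, $r\le t$, is a diffusion whose drift differs from
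$b_v$ only during $[t-1,t]$, and then by a bounded amount. By Girsanov's
theorem, its law has a density with respect to that of $X$ whose second moment
is bounded. Apply the Cauchy--Schwarz inequality.
\end{proof}

We measure the slope of $v$ using the lattice differences
\[
\delta_k(t,x):=v(t,x+k)-v(t,x),\quad k\in\Z^n,
\qquad\text{and}\qquad \delta:=(\delta_{e_1},\dots,\delta_{e_n}).
\]
Lattice translates of $v$ are solutions. So, by Lemma~\ref{lem:ito}, each
$\delta_k(t,X_t)$ is a bounded supermartingale under $\PP^v_{s,x}$. Therefore
\[
y(t):=\sum_{j=1}^n\E^v_{s,x}\big(\delta_{e_j}+\delta_{-e_j}\big)(t,X_t)
\]
is bounded and non-increasing.

\begin{lemma}\label{lem:decay}
Let $v$ be a solution on $[s,T]$, and assume that $y(T)\ge0$. Then
\[
y(t)+\E\,|\delta(T,X_T)-\delta(t,X_t)|^2\le\frac{C}{1+t-s}
\qquad\text{for all $t\in[s,T]$.}
\]
\end{lemma}

\begin{proof}
Let $a(t)$ be the sum of $\E|D\delta_k(t,X_t)|^2$ over
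$k\in\{\pm e_1,\dots,\pm e_n\}$. By Lemma~\ref{lem:ito}, $y'\le-ca$. On the
other hand,
\[
(\delta_{e_j}+\delta_{-e_j})(t,x)=\delta_{e_j}(t,x)-\delta_{e_j}(t,x-e_j)
=\int_0^1e_j\cdot D\delta_{e_j}(t,x-\theta e_j)\,d\theta .
\]
So Lemma~\ref{lem:shift} gives $y^2\le Ca$, and hence $y'\le-cy^2$, on
$[s+1,T]$. Since $y$ is bounded and non-negative, the bound on $y(t)$ follows.

Now apply It\^o's formula to
$(\delta_{e_j}(r,X_r)-\delta_{e_j}(t,X_t))^2$ for $r\in[t,T]$. The differences
are bounded, and so the drift is at most $C|D\delta_{e_j}|^2$. Thus
\[
\E\,|\delta(T,X_T)-\delta(t,X_t)|^2\le C\int_t^Ta(r)\,dr
\le C\big(y(t)-y(T)\big)\le Cy(t).\qedhere
\]
\end{proof}

From here until Lemma~\ref{lem:tail}, solutions are defined on $[0,\infty)$.

\begin{lemma}\label{lem:momentum}
Under each $\PP^v_{s,x}$, the limit $\Pi:=\lim_{t\to\infty}\delta(t,X_t)$
exists almost surely, and $|\Pi|\le R$. Let $m(t,x):=\E^v_{t,x}\Pi$ and
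$M_t:=m(t,X_t)=\E[\Pi|\mathcal F_t]$. Then
\begin{gather}
\E^v_{s,x}|\Pi-M_t|^2\le\E^v_{s,x}|\Pi-\delta(t,X_t)|^2\le\frac C{1+t-s}
\qquad\text{for all $t\ge s$,}\label{eq:variance}\\
v(t,x')-v(t,x)\ge m(t,x)\cdot(x'-x)-C
\qquad\text{for all $t$, $x$, and $x'$.}\label{eq:convex}
\end{gather}
\end{lemma}

\begin{proof}
Each bounded supermartingale $\delta_k(t,X_t)$ has a limit $\Pi_k$, with
$|\Pi_k|\le R|k|$. By Lemma~\ref{lem:ito}, $\En^v_\infty(\delta_k)<\infty$.
We have
\[
(\delta_{k+l}-\delta_k-\delta_l)(t,x)=\int_0^1l\cdot D\delta_k(t,x+\theta l)\,d\theta .
\]
By Lemma~\ref{lem:shift}, this quantity, evaluated at $X_t$, tends to zero in
mean along some sequence of times going to infinity. So
$\Pi_{k+l}=\Pi_k+\Pi_l$. Therefore $\Pi_k=\Pi\cdot k$ for all $k$, and
$|\Pi|\le R$.

It follows that $y$ decreases to zero. So Lemma~\ref{lem:decay} applies for
every $T$, and gives the second inequality in~\eqref{eq:variance}. The first
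holds because $M_t$ is a conditional expectation. Finally, the supermartingale
property gives $\delta_k(t,x)\ge m(t,x)\cdot k$ for every $k\in\Z^n$. Taking
$k$ nearest to $x'-x$, we get~\eqref{eq:convex}.
\end{proof}

The next lemma bounds the energy of the difference of two solutions by the
product of an error in slope and an error in position.

\begin{lemma}\label{lem:key}
Let $v$ and $v'$ be solutions, and let $w:=v-v'$. Let $X$ and $X'$ have laws
$\PP^v_{s,x}$ and $\PP^{v'}_{s,x}$, coupled in any way. Then, with
$M_t:=m(t,X_t)$ and $M'_t:=m'(t,X'_t)$,
\begin{align*}
c\big(\En^v_t(w)+\En^{v'}_t(w)\big)
&\le\E\,w(t,X_t)-\E\,w(t,X'_t)\\
&\le\E\,(M_t-M'_t)\cdot(X_t-X'_t)+C .
\end{align*}
\end{lemma}

\begin{proof}
For the first inequality, apply Lemma~\ref{lem:ito} to $(v,v')$ and to
$(v',v)$, and add. For the second, apply~\eqref{eq:convex} to $v$ at the point
$X_t$ and to $v'$ at the point $X'_t$, and add.
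\end{proof}

\begin{lemma}[comparison with a plane wave]\label{lem:plane}
Let $|p|\le R$ and $T\ge1$. Put $\sigma:=\E^v_{s,x}|\Pi-p|^2$ and
$f:=v-\ell_p$. Then
\begin{gather*}
\En^v_{s+T}(f)+\En^{\ell_p}_{s+T}(f)\le C(1+\sigma T)\qquad\text{and}\\
\E^v_{s,x}|X_{s+T}-x-TD\bH(p)|^2\le CT(1+\sigma T).
\end{gather*}
\end{lemma}

\begin{proof}
Let $J$ be the sum of the two energies, which is finite. By
\eqref{eq:corrector}, under $\PP^v$, the process $\psi_p(t,X_t)$ has drift
$(b_v-b_{\ell_p})\cdot D\psi_p$, of size at most $C|Df|$. Its martingale part
has bounded coefficients. Since $D_p\varphi_p$ is bounded,
\begin{equation}\label{eq:position}
\E^v_{s,x}|X_{s+T}-x-TD\bH(p)|^2\le CT(1+J).
\end{equation}
The same bound holds under $\PP^{\ell_p}_{s,x}$, where the drift vanishes.

We apply Lemma~\ref{lem:key} with $v'=\ell_p$, for which $M'_t=p$. Since
$\E|M_{s+T}-p|^2\le\sigma$, we get
$J\le C\sqrt{\sigma T(1+J)}+C$. Hence $J\le C(1+\sigma T)$. The second
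statement now follows from~\eqref{eq:position}.
\end{proof}

\begin{lemma}\label{lem:velocity}
Under $\PP^v_{0,0}$, we have $\E|X_t-tD\bH(\Pi)|^2\le C(1+t)$ for all $t$, and
$X_t/t$ converges almost surely to $D\bH(\Pi)$.
\end{lemma}

\begin{proof}
Let $r\ge1$. Condition on $\mathcal F_r$ and apply Lemma~\ref{lem:plane} with
$s=T=r$ and $p=M_r$. By~\eqref{eq:variance}, the mean of $\sigma$ is at most
$C/r$, and so $\E|X_{2r}-X_r-rD\bH(M_r)|^2\le Cr$. Using~\eqref{eq:variance}
again, we obtain
\[
\|X_{2r}-X_r-rD\bH(\Pi)\|_{L^2}\le C\sqrt r .
\]
Sum over those $r=t/2,t/4,\dots$ that are at least $1$. The remaining interval
has length less than $2$ and contributes a bounded amount. This proves the
first statement.

By the Borel--Cantelli lemma, $X_t/t$ converges almost surely along $t=j^2$.
The drift is bounded, and so the oscillation of $X$ on $[j^2,(j+1)^2]$ is
almost surely $o(j^2)$.
\end{proof}

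We now turn to the tail $\sigma$-field, beginning with a fact about plane
waves.

\begin{lemma}\label{lem:overlap}
For each $\rho\ge1$, there is $\kappa(\rho)>0$ such that the following holds
for all sufficiently large integers $T$. Let $|p|\le R$ and
$|x-x'|\le\rho\sqrt T$, and let $\gamma$ and $\gamma'$ be the laws of $X_{s+T}$
under $\PP^{\ell_p}_{s,x}$ and $\PP^{\ell_p}_{s,x'}$. Then
\[
\gamma(E^c)+\gamma'(E)\ge\kappa(\rho)\qquad\text{for all Borel sets $E$.}
\]
\end{lemma}

\begin{proof}
At integer times, the process is a homogeneous Markov chain whose kernel
commutes with lattice translations. By the Gaussian lower bound, there is
$\theta\in(0,1/2]$, independent of $p$, such that a step from $z$ may be
generated as follows. With probability $\theta$, there is a \emph{success}, and
the chain moves to $\lfloor z\rfloor+U+\xi$. Here $U$ and $\xi$ are independent
and uniform on $[0,1)^n$ and $\{0,1\}^n$, respectively. Otherwise, the chain
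moves according to a residual kernel, which also commutes with lattice
translations and has bounded mean displacement.

Let $Z$ be the chain started at $x$ with the terms $\xi$ left out, and let $N$
be the number of successes in $T$ steps. Then $Z_T+\xi_1+\dots+\xi_N$ has law
$\gamma$, where the $\xi_i$ are independent of $Z$ and $N$. Construct $Z'$
likewise from $x'$, with the same successes and the same variables $U$. After
the first success, $Z-Z'$ lies in $\Z^n$, and from then on we give the two
chains the same increments.

The time of the first success is geometric, and so the mean of
$|Z_T-Z'_T-(x-x')|$ is bounded. Thus, for large $T$, with probability at least
$1/2$,
\[
N\ge\theta T/2,\qquad Z_T-Z'_T\in\Z^n,\qquad\text{and}\qquad
|Z_T-Z'_T|\le2\rho\sqrt T .
\]
Condition on such values of $N$, $Z_T$, and $Z'_T$. The two conditional laws
are then products of binomial distributions on the same coset of $\Z^n$, offset
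by at most $C\rho\sqrt N$. By the local de Moivre--Laplace theorem, they have a
common part whose mass is bounded below in terms of $\rho$. Averaging gives the
result.
\end{proof}

\begin{lemma}\label{lem:tail}
Under $\PP^v_{0,0}$, every tail event of $X$ agrees almost surely with an event
determined by $\Pi$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be a tail event, and put $h(t,x):=\PP^v_{t,x}(\mathcal A)$.
Then $h(t,X_t)$ converges almost surely to $1_{\mathcal A}(X)$. Take two copies
$X$ and $X'$ of the process that have the same value of $\Pi$ and are
conditionally independent given this value. It suffices to show that
$1_{\mathcal A}(X)=1_{\mathcal A}(X')$ almost surely, for then
$\PP(\mathcal A|\Pi)$ takes only the values $0$ and $1$.

Write $\sigma(t,x,p):=\E^v_{t,x}|\Pi-p|^2$. Fix $\rho\ge1$ and, for each
integer $t\ge1$, let $G_t$ be the event that
\[
|X_t-X'_t|\le\rho\sqrt t,\qquad\sigma(t,X_t,M_t)\le\rho/t,
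\qquad\text{and}\qquad\sigma(t,X'_t,M_t)\le\rho/t .
\]
Observe that $\sigma(t,X'_t,M_t)=\sigma(t,X'_t,M'_t)+|M_t-M'_t|^2$. So
\eqref{eq:variance}, Lemma~\ref{lem:velocity}, and Markov's inequality give
$\PP(G_t^c)\le C/\rho$.

Suppose that $G_t$ occurs, with $t$ large, and put $x:=X_t$, $x':=X'_t$, and
$p:=M_t$. Let $\mu$ and $\mu'$ be the laws of the position at time $2t$ under
$\PP^v_{t,x}$ and $\PP^v_{t,x'}$. Let $\gamma$ and $\gamma'$ be the
corresponding laws for $\ell_p$. By Lemmas~\ref{lem:ito} and~\ref{lem:plane},
\[
\Ent(\gamma|\mu)\le C\rho\qquad\text{and}\qquad\Ent(\gamma'|\mu')\le C\rho .
\]
Assume that $h(t,x)\ge1-\epsilon$ and $h(t,x')\le\epsilon$, where
$\epsilon<1/2$. The set $E:=\{h(2t,\cdot)\ge1/2\}$ then satisfies
$\mu(E^c)\le2\epsilon$ and $\mu'(E)\le2\epsilon$. From~\eqref{eq:entropy} and
Lemma~\ref{lem:overlap}, we deduce that
\[
\kappa(\rho)\le\gamma(E^c)+\gamma'(E)\le\frac{C\rho}{\log(1/2\epsilon)} .
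\]
This is impossible if $\epsilon$ is small enough in terms of $\rho$. The same
argument applies with $\mathcal A$ replaced by its complement.

Letting $t$ tend to infinity, we see that
$1_{\mathcal A}(X)\ne1_{\mathcal A}(X')$ has probability at most $C/\rho$.
Since $\rho$ is arbitrary, the lemma is proved.
\end{proof}

It remains to construct solutions.

\begin{lemma}\label{lem:existence}
Let $\nu$ be a probability measure supported in $\{|p|\le R_0\}$. Then there is
a solution $v$ of~\eqref{eq:dp} with $\nu_v=\nu$, whose gradient is bounded in
terms of $R_0$.
\end{lemma}

\begin{proof}
Choose probability measures $\nu_T$, finitely supported in the same ball, that
converge weakly to $\nu$ as $T\to\infty$. Fix $T$, and let $\nu_T$ give mass
$\beta_i>0$ to $p_i$, for $1\le i\le N$. For $a\in\R^N$, define
\[
g^a(x):=\log\sum_i e^{a_i+\ell_{p_i}(T,x)}
\qquad\text{and}\qquad
\pi_i^a(x):=e^{a_i+\ell_{p_i}(T,x)-g^a(x)} .
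\]
The gradient of $g^a$ is the mean of the $D\ell_{p_i}$ under the weights
$\pi^a$. Its Hessian is the mean of the $D^2\ell_{p_i}$ plus the covariance of
the $D\ell_{p_i}$. Both are bounded in terms of $R_0$ alone. So
Lemma~\ref{lem:bernstein} provides a solution $v^a$ on $[0,T]$ with terminal
value $g^a$, whose gradient is bounded independently of $a$, $N$, and $T$.

By Lemma~\ref{lem:ito}, inequalities between solutions at time $T$ persist at
earlier times. So $v^a(0,0)\ge\max_ia_i$ and
$|v^a-v^{a'}|\le\max_i|a_i-a'_i|$. The function
\[
a\mapsto\sum_i\beta_ia_i-v^a(0,0)
\]
is therefore continuous and at most $-\sum_i\beta_i(\max_ja_j-a_i)$. It is
unchanged when a constant is added to all the $a_i$. Hence it attains its
maximum at some $a$.

Let $a':=a+\epsilon\xi$, with $\xi\in\R^N$ and $\epsilon>0$. Maximality and
Lemma~\ref{lem:ito} give
\begin{align*}
\epsilon\sum_i\beta_i\xi_i\le(v^{a'}-v^a)(0,0)
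&\le\E^{v^{a'}}_{0,0}(g^{a'}-g^a)(X_T)\\
&=\epsilon\,\E^{v^{a'}}_{0,0}\sum_i\xi_i\pi^a_i(X_T)+O(\epsilon^2).
\end{align*}
Since $v^{a'}-v^a=O(\epsilon)$ uniformly, the same lemma shows that the entropy
of $\PP^{v^{a'}}_{0,0}$ relative to $\PP^{v^a}_{0,0}$ is $O(\epsilon)$. So
these laws converge to one another in total variation. Dividing by $\epsilon$,
letting $\epsilon\to0$, and using that $\xi$ is arbitrary, we find that
$\E^{v^a}_{0,0}\pi^a_i(X_T)=\beta_i$ for all $i$.

Work now under $\PP^{v^a}_{0,0}$, and let $P$ be a random vector that, given
$X$, equals $p_i$ with probability $\pi_i^a(X_T)$. We have just shown that $P$
has law $\nu_T$. Fix $j$, and put
$\Lambda(\theta):=\log\E[e^{\theta P\cdot e_j}|X_T]$. Then
\[
\delta_{\pm e_j}(T,X_T)=\Lambda(\pm1).
\]
Since $|P|\le R_0$, the second derivative of $\Lambda$ on $[-1,1]$ is at least
$c$ times the conditional variance of $P\cdot e_j$. So this variance is at most
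$C(\Lambda(1)+\Lambda(-1))$. Also, by Jensen's inequality,
\[
0\le\Lambda(1)-\E[P\cdot e_j|X_T]\le\Lambda(1)+\Lambda(-1).
\]
It follows that $y(T)\ge0$ and that $\E|P-\delta(T,X_T)|^2\le Cy(T)$. Applying
Lemma~\ref{lem:decay}, we conclude that
\begin{equation}\label{eq:approx}
\E|P-\delta(t,X_t)|^2\le\frac C{1+t}\qquad\text{for all $t\in[0,T]$.}
\end{equation}

Let $T$ tend to infinity along a sequence for which $v^a-v^a(0,0)$ converges
locally, together with its derivatives, to a solution $v$ on $[0,\infty)$. The
drifts are uniformly bounded and converge locally, with their derivatives. So,
for fixed $t$, the laws of $\delta(t,X_t)$ converge to the corresponding law
for $v$. By~\eqref{eq:approx}, this law is within $C(1+t)^{-1/2}$ of $\nu$ in
the quadratic Wasserstein distance. Letting $t\to\infty$ gives $\nu_v=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements about $\Pi$ are contained in Lemmas~\ref{lem:momentum},
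\ref{lem:velocity}, and~\ref{lem:tail}. Surjectivity is
Lemma~\ref{lem:existence}.

To prove injectivity, let $v$ and $v'$ be solutions vanishing at $(0,0)$ with
$\nu_v=\nu_{v'}$, and put $w:=v-v'$. Couple their optimal processes, started at
the origin, in such a way that $\Pi=\Pi'$. By~\eqref{eq:variance} and
Lemma~\ref{lem:velocity},
\[
\|M_t-M'_t\|_{L^2}\le C(1+t)^{-1/2}
\qquad\text{and}\qquad
\|X_t-X'_t\|_{L^2}\le C(1+t)^{1/2}.
\]
So Lemma~\ref{lem:key} shows that $\En^v_\infty(w)$ and $\En^{v'}_\infty(w)$
are finite.

This has two consequences, both by Lemma~\ref{lem:ito}. Firstly, the entropy of
$\PP^{v'}$ relative to $\PP^v$ on $\mathcal F_t$ is bounded in $t$. The
densities are therefore uniformly integrable, and $\PP^{v'}$ is absolutely
continuous with respect to $\PP^v$ on the whole path space. Secondly,
$w(t,X_t)$ converges almost surely and in $L^1$, under each of the two laws, to
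the tail variable $w_\infty:=\limsup_{t\to\infty}w(t,X_t)$.

Let $\Theta:=\lim X_t/t$. By Lemmas~\ref{lem:velocity} and~\ref{lem:tail},
there is a Borel function $F$ such that $w_\infty=F(\Theta)$ almost surely
under $\PP^v$. By absolute continuity, the same holds under $\PP^{v'}$. But
$\Theta$ has the same law under both. So $\E^vw_\infty=\E^{v'}w_\infty$, and
the first inequality of Lemma~\ref{lem:key} gives $\En^v_\infty(w)=0$. The
transition densities are positive, and so $Dw=0$ everywhere. Subtracting the
two equations now yields $\partial_tw=0$. Hence $v=v'$.

Finally, consider the compact set of solutions with $v(0,0)=0$ and $|Dv|\le R$.
For fixed $t$, the law of $\delta(t,X_t)$ is continuous on this set. By
\eqref{eq:variance}, it converges to $\nu_v$ uniformly in $v$. So
$v\mapsto\nu_v$ is continuous there. By Lemma~\ref{lem:existence} and
injectivity, the solutions whose measures are supported in a given compact set
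form a closed subset of one such set. A continuous bijection between compact
Hausdorff spaces is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Let $v$ be any solution of~\eqref{eq:dp}. Under $\PP^v_{0,0}$, the process
$Q_t:=\partial_tv(t,X_t)$ is a bounded martingale. We first show that its limit
is $-\bH(\Pi)$.

Let $t\ge2$, and consider the $\mathcal F_t$-measurable random function
$f:=v-\ell_{M_t}$. By Lemma~\ref{lem:plane} and~\eqref{eq:variance}, we have
$\E\int_t^{2t}|Df(r,X_r)|^2dr\le C$. So there is $r\in[t+1,2t]$ such that
$\E|Df(r,X_r)|^2\le C/t$. Subtracting the two equations, and using that the
third derivatives of $f$ are bounded, we get, for $0<\epsilon\le1$,
\[
|\partial_tf(r,x)|\le|\Delta f(r,x)|+C|Df(r,x)|
\le C\epsilon+\frac C\epsilon\Big(|Df(r,x)|+\sum_j|Df(r,x+\epsilon e_j)|\Big).
\]
Take $\epsilon:=t^{-1/4}$, and apply Lemma~\ref{lem:shift} conditionally on
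$\mathcal F_t$. This gives $\E|Q_r+\bH(M_t)|\le Ct^{-1/4}$, from which the
claim follows.

So $Q_t=-\E[\bH(\Pi)|\mathcal F_t]$. Since $X_t$ has a positive density for
$t>0$, we see that $\partial_tv$ is identically $-\lambda$ if and only if
$\nu_v$ is carried by $\Sigma:=\{\bH=\lambda\}$. By Lemma~\ref{lem:bernstein},
every $C^2$ solution $u$ of~\eqref{eq:stat} gives such a solution
$v=u-\lambda t$. Theorem~\ref{thm:main} therefore identifies the solutions
of~\eqref{eq:stat} vanishing at the origin, homeomorphically, with the
probability measures on $\Sigma$.

The set $\Sigma$ is empty if $\lambda<\lambda_0$, and a single point if
$\lambda=\lambda_0$. If $\lambda>\lambda_0$, it is the boundary of a smooth
strictly convex body. Its Gauss map $D\bH/|D\bH|$ is then a homeomorphism onto
$S^{n-1}$, and it takes $\Pi$ to the limit of $X_t/|X_t|$.

It remains to prove~\eqref{eq:maxplus}. The function $m$ is now independent of
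$t$. Since $m(X_1)=\E[\Pi|\mathcal F_1]$, the vector $m(x)$ lies in the convex
hull of $\supp\nu_u$ for almost every $x$. So~\eqref{eq:convex} with $x'=0$,
together with the continuity of $u$, gives
\[
u(x)\le u(0)+\max_{p\in\supp\nu_u}p\cdot x+C\qquad\text{for all $x$.}
\]
In the other direction, \eqref{eq:convex} shows that
$\liminf_{\epsilon\downarrow0}\epsilon u(x/\epsilon)\ge m(z)\cdot x$ for every
$z$. Since $m(X_t)$ converges almost surely to $\Pi$, every point of
$\supp\nu_u$ is a limit of values of $m$. This completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

Our first example checks that, when the equation can be linearised, the
representing measure is the classical one.

\begin{example}
Let $H(x,p):=|p|^2+a(x)\cdot p+V(x)$, with $a$ and $V$ smooth and periodic.
Then $v$ satisfies~\eqref{eq:dp} exactly when $h:=e^v$ satisfies
$\partial_th+\Delta h+a\cdot Dh+Vh=0$. Given a compactly supported probability
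measure $\nu$, put
\[
v:=\log\int e^{\ell_p}\,d\nu(p).
\]
The optimal process of $v$ is a Doob transform, and its law is
$\int\PP^{\ell_p}_{0,0}\,d\nu(p)$. So $\nu_v=\nu$. The theorems say that every
solution has this form.

Now take $n\ge2$ and replace $|p|^2$ by $p\cdot Sp$, where $S$ is positive
definite and not a multiple of the identity. Alternatively, replace it by
$(1+|p|^2)^{q/2}$ with $q>1$ and $q\ne2$. The exponential substitution no longerlinearises the equation, but both theorems continue to apply.
\qed
\end{example}

The second example extends the parametrisation of the entire solutions of
Burgers' equation in~\cite{GS} to other convex fluxes.

\begin{example}
Take $n=1$ and $H=f(p)$, where $f''>0$ and~\eqref{eq:growth} holds. If $v$ is a
solution of~\eqref{eq:dp}, then $z(t,x):=\partial_xv(-t,x)$ is a bounded
solution of the viscous conservation law
\[
\partial_tz=\partial_x^2z+\partial_xf(z)
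\]
for $t\le0$. It extends uniquely to a bounded solution for all time.
Conversely, a bounded entire solution $z$ determines $v$ up to a constant,
through $\partial_xv=z$ and $\partial_tv=-\partial_xz-f(z)$, with $z$ evaluated
at time $-t$. So the bounded entire solutions are in bijection with the
compactly supported probability measures on $\R$.

Dirac masses give the constant solutions. Measures with two atoms give the
viscous shock profiles and their translates, as one sees by applying
Theorem~\ref{thm:stat} in the frame moving at the Rankine--Hugoniot speed.
\qed
\end{example}

Finally, neither the strict convexity nor the noise can simply be dropped.

\begin{example}
If $H=0$, then the derivatives $\partial_jv$ of a solution of~\eqref{eq:dp}
become, on reversing time, bounded ancient solutions of the heat equation. They
are therefore constant. So every solution is a plane wave, and only Dirac
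masses occur.

If instead we remove the Laplacian and consider $|u'|^2=1$ on $\R$, then
$u_a(x):=\max(x,-x-a)$ solves the deterministic dynamic programming equation
for every $a>0$. All these functions vanish at the origin and have the same
optimal path from there. So the exit law does not distinguish them. They are
distinguished by their max-plus measures, as in~\cite{AGW,walsh}.
\qed
\end{example}

\end{document}
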